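\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\NSPACE}{\mathsf{NSPACE}}
\newcommand{\Winit}{W_{\mathrm{init}}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Sol}{Sol}

\begin{document}

\title[Describing solution sets in linear space]{Solution sets for equations over free groups can be described in linear space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an EDT0L description of all solutions, in reduced words, of an equation over a free group or a free monoid with involution can be computed in nondeterministic space linear in the bit length of the input. The same space suffices to decide whether there are no, finitely many or infinitely many solutions. A sublinear bound for monoids would yield a simulation of nondeterministic linear time in sublinear space.

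With few variables much less is needed. For an equation with $n$ symbols and $m$ variables over a free monoid with involution, we compute the description in time $n^{\Oh(m^2)}$, or in deterministic space $(m\log n)^{\Oh(1)}$.
\end{abstract}

\maketitle

\subsection*{Introduction}
Ciobanu, Diekert and Elder \cite{CDE} proved that the solutions of an equation over a free group, or a free monoid with involution, are produced by a trim automaton labeled by endomorphisms. For an input of $n$ symbols they construct this automaton in $\NSPACE(n\log n)$, and its size is $2^{\Oh(n\log n)}$. In this paper we improve their theorem in two ways.

First, we replace $n\log n$ by the bit length $N$ of the input, however the symbols are encoded. In particular, the solvable equations over free groups form a context-sensitive language. We also show that going below linear space in the monoid case would have an unexpected consequence for Turing machines.

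Second, in the monoid case we remove the length of the equation from the exponent. With $m$ variables there is an automaton of size $n^{\Oh(m^2)}$, and it can be constructed in space polynomial in $m$ and $\log n$. Thus, for each fixed $m$, the full solution set has a description of polynomial size.

The closest earlier result is due to Je\.z. He showed that \emph{solvability} of word equations \emph{without involution} is in nondeterministic linear space, first for a fixed number of variables \cite{J16} and then in general \cite{J22}; see \cite{DNT} for a recent account. Our first theorem contains his. For free groups, and for the description of all solutions, the best published bound we know is still that of \cite{CDE}; see the survey \cite{CL}. Polynomial time algorithms have been published for one and two variables over free monoids \cite{CP,DP}, and for one variable over free groups \cite{BGM}.

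The proof of the first theorem is short. We compress the input by the classical block argument behind Lempel--Ziv bounds \cite{ZL}, and then call the algorithm of \cite{CDE}. The second theorem needs a new construction. Its framework of popping and compressing comes from \cite{J16,CDE}, and its use of factors lying over a cut from \cite{PR}. We cut solutions at occurrences of a few marker words, in the spirit of Plandowski's factorizations \cite{Pl} and of synchronizing sets \cite{KK}. The Critical Factorization Theorem then shows that each transition is governed by $\Oh(m^2)$ unknown words, and we enumerate the possibilities as sign conditions of real polynomials. Polynomials were applied to word equations before, for instance in \cite{Sa}.

We do not settle the conjecture of Plandowski and Rytter \cite{PR} that word equations are in $\mathsf{NP}$. We do not know whether the exponent $m^2$ can be lowered to $m$. For free groups we obtain the second theorem only with the number of \emph{occurrences} of variables in place of $m$.

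\subsection*{Article organisation}
Section~\ref{sec:prelim} fixes notation and quotes the results we use, and Section~\ref{sec:main} states our theorems. The linear space bound is proved in Section~\ref{sec:linear}. Most of the work is in Section~\ref{sec:few}, which treats few variables. Section~\ref{sec:example} illustrates that construction.

\section{Preliminaries}\label{sec:prelim}

\subsection{Words and periods}
Let $A_\pm=A_+\cup\{\ov a\mid a\in A_+\}$ be a nonempty alphabet with an involution without fixed points. Let $A=A_\pm\cup\{\#\}$ with $\ov\#=\#$. Involutions extend to words by $\ov{uv}=\ov v\,\ov u$, and $1$ is the empty word. By $\F\subseteq A_\pm^*$ we denote the \emph{reduced} words, those with no factor $a\ov a$.

The \emph{points} of a word $w=w_1\cdots w_\ell$ are $0,\dots,\ell$, and $w[x,y]$ is the factor between the points $x$ and $y$. We write $\per(w)$ for the least period, and call $w$ \emph{$p$-periodic} if $\per(w)\le p$. A number $\delta\ge1$ is a \emph{local period} at the point $c$ if $w_i=w_{i+\delta}$ for all $c-\delta<i\le c$ for which both letters exist. We use two classical facts \cite{Lo}.
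\begin{itemize}
\item \emph{Fine and Wilf.} If two factors of a word have periods $q$ and $q'$ and overlap in at least $q+q'$ letters, then their union has period $\gcd(q,q')$.
\item \emph{Critical Factorization Theorem.} If $|w|\ge2$, then $w$ has an interior point at which the least local period is $\per(w)$. Such a point is called \emph{critical}.
\end{itemize}

\subsection{Equations and their descriptions}
An \emph{equation} is a pair $(U,V)$ of words over $A_\pm$ and variables $X_1,\ov{X_1},\dots,X_m,\ov{X_m}$, where each $X_i$ or its bar occurs. Its \emph{size} is $n=|A|+|UV|$. A \emph{solution} maps the variables to $\F$, respects the involution, and makes $U$ and $V$ equal. Equality is meant in $A_\pm^*$ in the \emph{monoid case}, and in the free group over $A_+$ in the \emph{group case}. The solutions form a set $\Sol(U,V)\subseteq\F^m$.

\begin{definition}
Let $C\supseteq A$ be an alphabet with letters $c_1,\dots,c_m$. Let $\cA$ be a nondeterministic finite automaton (NFA) labeled by endomorphisms of $C^*$. We say that $\cA$ \emph{describes} $R\subseteq\F^m$ if it is trim, if
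\[R=\{(h(c_1),\dots,h(c_m))\mid h\in L(\cA)\},\]
and if $\cA$ has a directed cycle exactly when $R$ is infinite.
\end{definition}

In that case $\{w_1\#\cdots\#w_m\mid (w_1,\dots,w_m)\in R\}$ is an EDT0L language, and $\cA$ is empty exactly when $R$ is. It helps to view the letters of $C\setminus A$ as registers. A path labeled $h_1,\dots,h_t$ yields the \emph{valuation} $\alpha=h_1\cdots h_t$. A further transition $h$ performs the simultaneous assignment $c:=h(c)$.

\begin{theorem}[{\cite[main theorem]{CDE}}]\label{thm:cde}
In both cases, an NFA describing $\Sol(U,V)$ with $|C|\in\Oh(n)$ can be computed in $\NSPACE(n\log n)$. Emptiness and finiteness of $\Sol(U,V)$ can be decided in the same space.
\end{theorem}

\subsection{Complexity}
As in \cite{CDE}, machines have a read-only input tape and a write-only output tape, and only the work tape counts. The generators and the variables $X_i$ have arbitrary distinct binary names. The input lists $A_+$ and then spells out $U$ and $V$, using a fixed set of extra characters for bars and separators. Its length is denoted by $N$. This covers every prefix-free encoding. Since the names are distinct,
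\begin{equation}\label{eq:names}
|A|+m\in\Oh(N/\log N).
\end{equation}

\begin{theorem}[{Renegar \cite[Proposition 4.1]{Re}}]\label{thm:signs}
Consider $s$ polynomials of degree at most $d\ge2$ in $k$ variables, with integer coefficients of at most $b$ bits. They take $(sd)^{\Oh(k)}$ sign vectors on $\mathbb R^k$. These can be listed in time $b^{\Oh(1)}(sd)^{\Oh(k)}$. They can also be listed in parallel time, and hence in deterministic space, $(k\log(sdb))^{\Oh(1)}$.
\end{theorem}

\section{Linear space and few variables: the main results}\label{sec:main}

\begin{theorem}\label{thm:linear}
Let $(U,V)$ be an equation of bit length $N$ over a free group or a free monoid with involution. An NFA describing $\Sol(U,V)$ with $|C|\in\Oh(N/\log N)$ can be computed in $\NSPACE(N)$. Emptiness and finiteness of $\Sol(U,V)$ can be decided in $\NSPACE(N)$.
\end{theorem}

Numbering the symbols gives $N\in\Oh(n\log n)$, so this contains Theorem~\ref{thm:cde}. If $s$ distinct symbols are used, the space drops to $\Oh(n\log s)$ and the size of the NFA to $s^{\Oh(n)}$. The next statement is evidence that the bound is the right one in terms of $N$, as we know of no simulation of the kind it mentions.

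\begin{proposition}\label{prop:barrier}
Suppose that solvability in the monoid case is in $\NSPACE(o(N))$. Then every language accepted by a nondeterministic multitape Turing machine in linear time is accepted in sublinear nondeterministic space.
\end{proposition}

For the remaining results the symbols are numbered, and $m\ge1$.

\begin{theorem}\label{thm:few}
Let $(U,V)$ be an equation of size $n$ in $m$ variables over a free monoid with involution. An NFA describing $\Sol(U,V)$ with $|C|\in n^{\Oh(1)}$ can be computed deterministically in time $n^{\Oh(m^2)}$, and also in space $(m\log n)^{\Oh(1)}$. The same bounds hold for deciding emptiness and finiteness.
\end{theorem}

\begin{corollary}\label{cor:group}
Consider an equation over a free group whose coefficients are reduced words and in which variables occur $k\ge1$ times. Then the conclusion of Theorem~\ref{thm:few} holds with $k$ in place of $m$.
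\end{corollary}

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}

We shall introduce auxiliary variables. Suppose that forgetting them maps the new solution set onto the old one with finite fibres. Then an NFA describing the new set also describes the old one: we keep only the letters $c_1,\dots,c_m$.

\subsection{Shortening a system}

\begin{lemma}\label{lem:single}
In the monoid case, a system $(U_i,V_i)_{1\le i\le s}$ has the same solutions as a single equation whose size is linear in the size of the system.
\end{lemma}
\begin{proof}
Fix $a\in A_\pm$. For a letter $x$ put $U_x=U_1xU_2x\cdots xU_s$, and define $V_x$ likewise. Take the equation $(U_aU_{\ov a},\,V_aV_{\ov a})$. Comparing halves, a solution $\sigma$ satisfies $\sigma(U_a)=\sigma(V_a)$ and $\sigma(U_{\ov a})=\sigma(V_{\ov a})$. The words $\sigma(U_a)$ and $\sigma(U_{\ov a})$ differ exactly at the separators, and the same is true for $V$. So the separators match, and $\sigma(U_i)=\sigma(V_i)$ for all $i$. The converse is clear.
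\end{proof}

\begin{lemma}\label{lem:blocks}
Given a system of bit length $\Oh(N)$, we can compute in space $\Oh(N)$ a system with $\Oh(N/\log N)$ symbols. It arises by dropping repeated equations, replacing some factors $v$ of the sides by new variables $Y_v$, and adding the equations $Y_v=v$.
\end{lemma}
\begin{proof}
Choose $\lambda\in\Theta(\log N)$ such that there are at most $\sqrt N$ strings of length at most $\lambda$ over the input alphabet. After dropping repetitions, at most $\sqrt N$ equations have an encoding of length at most $\lambda$, and $\Oh(N/\lambda)$ have a longer one.

Cut each side greedily into blocks, each of which is a single symbol or has an encoding of length at most $\lambda$. Two consecutive blocks of a side together take more than $\lambda$ characters. Hence there are $\Oh(N/\lambda)$ blocks in all. Replace each block $v$ that is not a single symbol by $Y_v$. There are at most $\sqrt N$ distinct such $v$, so the defining equations have $\Oh(\lambda\sqrt N)$ symbols. With its symbols numbered, the result occupies $\Oh(N)$ bits.
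\end{proof}

\subsection{The monoid case}
The value of a block need not be reduced, whereas the value of $Y_v$ must be. We therefore cut the equation first.

Let $\gamma$ specify for each $X_i$ either that it is empty, or its first letter $a_i$ and last letter $b_i$. By \eqref{eq:names}, $\gamma$ takes $\Oh(N)$ bits. Erase the empty variables. Cut $U$ and $V$ between all adjacent symbols for which $\gamma$ predicts a factor $a\ov a$. For an assignment $\sigma$ in reduced words that agrees with $\gamma$, these cuts are exactly the places of such factors in $\sigma(U)$ and $\sigma(V)$. Hence $\sigma$ is a solution if and only if both sides have equally many pieces and corresponding pieces have equal values. All these values are reduced.

Discard $\gamma$ if the numbers of pieces differ. Otherwise apply Lemma~\ref{lem:blocks} to the system of pieces. Then enforce $\gamma$ by adding, for each $i$, either $X_i=1$ or the equations $X_i=a_iX_i'$ and $X_i=X_i''b_i$. Every auxiliary variable is uniquely determined and takes a reduced value. So the solutions of the new system correspond bijectively to the solutions of $(U,V)$ that agree with $\gamma$.

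By \eqref{eq:names} and Lemma~\ref{lem:single}, we obtain one equation of size $n'\in\Oh(N/\log N)$. We write it on the work tape and apply Theorem~\ref{thm:cde}, which uses space $\Oh(n'\log n')\subseteq\Oh(N)$. We run through all $\gamma$ and output the disjoint union of the automata, renamed to share $C$ and $c_1,\dots,c_m$. The union describes $\Sol(U,V)$. The same loop decides emptiness and finiteness.

\subsection{The group case}\label{sub:group}
Apply Lemma~\ref{lem:blocks} directly. Introduce variables for the prefixes of the sides, so that every equation has the form $xy=z$ with $x,y,z$ symbols or $1$. For reduced words, $xy=z$ holds in the free group if and only if
\[x=PR,\qquad y=\ov RQ,\qquad z=PQ\]
holds in $A_\pm^*$ for some reduced $P,Q,R$; see \cite[Section 4]{CDE}. Given $x$ and $y$, there are finitely many choices for $P,Q,R$. We obtain a monoid system of size $\Oh(N/\log N)$ whose solutions map onto $\Sol(U,V)$ with finite fibres. Lemma~\ref{lem:single} and Theorem~\ref{thm:cde} finish the proof of Theorem~\ref{thm:linear}.

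\subsection{Proof of Proposition~\ref{prop:barrier}}
We use the block decomposition of \cite{HPV}. Let a machine run for $T$ steps, with $T$ linear in the input length, and let it idle after accepting. Put $b=\lfloor\varepsilon\log T\rfloor$. Divide time into epochs of $b$ steps and the tapes into blocks of $b$ cells. During an epoch each head stays in its initial block and the two neighbouring ones. Guess and store the block displacement, in $\{-1,0,1\}$, of each head in each epoch. This takes $\Oh(T/\log T)$ bits.

A \emph{record} of an epoch has a constant number $r$ of binary fields of length $\Oh(b)$. They give the state, the head offsets and the contents of these blocks, before and after the epoch, and the displacements. For small $\varepsilon$ there are at most $\sqrt T$ legal records. Let $\Theta$ list them, with a letter $s$ between fields and a letter $t$ before and after each record. Let $\Theta'$ be the concatenation of all binary strings of the maximal field length.

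Take the equations $Z=\Theta$ and $Z'=\Theta'$. For each epoch take variables $F_1,\dots,F_r$ and the equations
\[Z=P\,t\,F_1\,s\cdots s\,F_r\,t\,Q,\qquad Z'=P_jF_jQ_j\quad(1\le j\le r),\]
with new variables $P,Q,P_j,Q_j$. The latter equations make each $F_j$ binary, so the former says that the $F_j$ form a legal record. Equate each ``before'' field with the matching ``after'' field of the last epoch that touched it, or with its initial value. Equate the displacements with the guessed ones, and the last state with the accepting one.

The system is solvable if and only if there is an accepting run with the guessed displacements. It has $\Oh(T/\log T)$ occurrences of variables and $\Oh(T)$ occurrences of four letters. So the equation from Lemma~\ref{lem:single} has $\Oh(T)$ bits. Each bit can be recomputed from the input and the guess in space $\Oh(\log T)$. The assumed algorithm now runs in total space $o(T)$. \qed

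\section{Proof of Theorem~\ref{thm:few}}\label{sec:few}

We first turn any list of \emph{moves} into an NFA that produces only solutions. We then attach a sequence of moves to each solution. Finally we show that all these moves lie in a list of length $n^{\Oh(m^2)}$.

\subsection{The initial word equation}
Following \cite{CDE}, put
\[\Winit=\#X_1\#\cdots\#X_m\#U\#V\#\ov U\#\ov V\#\ov{X_m}\#\cdots\#\ov{X_1}\#.\]
An assignment $\sigma$ without $\#$ satisfies $\sigma(U)=\sigma(V)$ if and only if $\sigma(\Winit)=\ov{\sigma(\Winit)}$.

Let $N_\F=\{1,0\}\cup A_\pm^2$ be the monoid with involution from \cite{CDE}, and let $\mu_0:A^*\to N_\F$ be its morphism. It sends a nonempty reduced word to the pair of its first and last letters, and every other nonempty word to $0$.

The alphabet $C$ consists of $A$, the letters $c_1,\dots,c_m$, $\Oh(m)$ \emph{power letters} $z_i,\ov{z_i}$, and polynomially many \emph{working letters}. The working letters carry an involution. There are enough of them, both self-involuting and not, for the polynomially long words of Subsection~\ref{sub:list}.

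\subsection{Extended equations and moves}
Let $W$ be a word over $A$, working letters and variables. Let $B(W)$ consist of $A$ and the working letters in $W$ or $\ov W$. An \emph{extended equation} is a pair $(W,\mu)$, where $\mu:B(W)\to N_\F$ agrees with $\mu_0$ on $A$ and respects the involution.

The \emph{initial} ones are the pairs $(W,\mu_0)$ where $W$ arises from $\Winit$ by erasing some pairs $X,\ov X$. They are kept as separate copies and are never the target of a move. We call $(W,\mu)$ \emph{final} if $W$ has no variables, $W=\ov W$, and $W$ begins with $\#w_1\#\cdots\#w_m\#$ where all $\mu(w_i)\ne0$.

\begin{definition}\label{def:move}
A \emph{move} from $(W,\mu)$ to $(W',\mu')$, where $W'=x_1\cdots x_k$, consists of the following data.
\begin{enumerate}
\item A substitution $\tau$ of the variables that respects the involution. It has the form $\tau(X)=vXv'$ or $\tau(X)=v\neq1$, where $v,v'$ are words over $A_\pm$, working letters and power letters.
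\item For each of the pairs $z_i,\ov{z_i}$ $(1\le i\le r)$ used in $\tau(W)$, a nonempty word $u_i$ over $A_\pm$ and working letters.
\item An extension of $\mu$, respecting the involution, to the power letters and the \emph{fresh} letters. These are the working letters outside $B(W)$ that occur, up to bars, in $\tau(W)$ or some $u_i$. We require $c\ne\ov c$ and $\mu(c)\in A_\pm^2$ for fresh $c$, and $\mu(z_i)=\mu(u_i)=\mu(u_iu_i)$.
\item A factorization $\tau(W)=f_1\cdots f_k$ into nonempty words. If $x_j$ is a variable or $\#$, then $f_j=x_j$. Otherwise $x_j$ is a working letter, $f_j$ contains neither variables nor $\#$, and $\mu'(x_j)=\mu(f_j)$.
\end{enumerate}
We also require \emph{progress}: the source is initial, or $\tau(W)\neq W$, or $|W'|<|W|$, or $|B(W')|>|B(W)|$.

A vector $e$ of $r$ positive integers is \emph{admissible} if, after substituting $u_i^{e_i}$ for $z_i$ and $\ov{u_i}^{\,e_i}$ for $\ov{z_i}$, we have $f_j=f_l$ whenever $x_j=x_l$, and $f_j=\ov{f_l}$ whenever $x_j=\ov{x_l}$.
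\end{definition}

\begin{lemma}\label{lem:exp}
For a move of total length $L$ with $r\ge1$, the admissible vectors, read in binary with the most significant digits first, are accepted by a deterministic automaton. It can be computed in time $L^{\Oh(r^2)}$, and also in space $(r\log L)^{\Oh(1)}$.
\end{lemma}
\begin{proof}
Consider one of the required equalities. After the substitution each symbol has become a power of a word of length at most $L$. The boundaries between these powers lie at points $\varphi(e)+c$. Here $0\le c\le L$, and $\varphi$ is linear with nonnegative coefficients of sum at most $L^2$. Let $\Psi$ consist of the coordinate functions and all differences of two such $\varphi$, and put $K=3L^2$.

The \emph{profile} of $e$ records $e$ modulo $\prod_i|u_i|$. For each $\psi\in\Psi$ it also records $\psi(e)$ if $|\psi(e)|\le K$, and the sign of $\psi(e)$ otherwise. The profile determines the order of the boundaries, the phase of each power at each boundary, and the length of each overlap of two powers up to $L^2$. Powers of $u$ and $v$ agree on an overlap as soon as they agree on its first $|u||v|$ letters. So the profile decides admissibility.

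For a digit vector $d$ we have $\psi(2e+d)=2\psi(e)+\psi(d)$ and $|\psi(d)|\le K$. So the profile of $e$ and the digit $d$ determine the profile of $2e+d$, and we take profiles as states. There are at most $L^{r^2}$ residue vectors. The rest of a profile is given by the signs of the functions $\psi-j$ with $|j|\le K$. Theorem~\ref{thm:signs} provides a list of $L^{\Oh(r)}$ candidates for these.
\end{proof}

\subsection{The NFA}
Given a list of moves, take as states the initial extended equations, the sources and targets of the moves, and one accepting state. The initial equations are the start states. From each final equation add the transition $c_i:=w_i$ $(1\le i\le m)$ to the accepting state. Realize each move by three stages, on states of its own.
\begin{enumerate}
\item[(a)] For one letter $c$ of each fresh pair, guess a reduced word with value $\mu(c)$ letter by letter. Store it in $c$, and its bar in $\ov c$.
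\item[(b)] If $r\ge1$, set all power letters to $1$ and run the automaton of Lemma~\ref{lem:exp}, forbidding a leading zero vector. On the digit vector $d$ assign $z_i:=z_iz_iu_i^{d_i}$, and the barred word to $\ov{z_i}$.
\item[(c)] For each pair $\{x_j,\ov{x_j}\}$ of working letters of $W'$ choose one index $j$. Assign $x_j:=f_j$ and, if $\ov{x_j}\ne x_j$, also $\ov{x_j}:=\ov{f_j}$. All these assignments are simultaneous.
\end{enumerate}
Let $\cA$ be the result after trimming.

\subsection{Soundness}
\begin{proposition}\label{prop:sound}
For any list of moves, every tuple produced by $\cA$ is a solution. If $\cA$ has a directed cycle, then it produces infinitely many.
\end{proposition}
\begin{proof}
Consider a path from a start state to $(W,\mu)$, with valuation $\alpha$ extended by the identity on variables. We claim two things.
\begin{itemize}
\item On $B(W)$ the map $\alpha$ respects the involution, satisfies $\mu_0\alpha=\mu$, and sends letters other than $\#$ into $A_\pm^+$.
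\item We have $\alpha(W)=\rho(\Winit)$ for a substitution $\rho$ of the variables that respects the involution and does not use $\#$.
\end{itemize}
Both hold at the start. Let $\tilde\alpha$ be the valuation after stages (a) and (b) of a move. It agrees with $\alpha$ on $B(W)$. It has the first property on fresh letters and power letters as well, since $\mu(u_iu_i)=\mu(u_i)$. By admissibility, the valuation $\alpha'$ after stage (c) satisfies $\alpha'(x_j)=\tilde\alpha(f_j)$ for \emph{all} $j$, and respects the involution on $B(W')$. Hence $\alpha'(W')=\tilde\alpha\tau(W)$, and both claims follow for $W'$.

At a final equation $\rho(\Winit)$ equals its bar. Moreover $\rho(X_i)=\alpha(w_i)$, which is reduced because $\mu(w_i)\ne0$. So the output is a solution.

The number of letters from $A$ in $\alpha(W)$ never decreases along a path, and it increases in a move with $\tau(W)\ne W$. A cycle through an extended equation contains such a move. Otherwise, by progress, the pair $(|W|,-|B(W)|)$ would decrease lexicographically all the way round. A cycle inside stage (a) or (b) lengthens the value of a letter that contributes to $\tilde\alpha\tau(W)$. As $\cA$ is trim, repeating any cycle gives arbitrarily long solutions.
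\end{proof}

\subsection{Completeness}\label{sub:complete}
Fix a solution $\sigma_0$. We first remove the parts of it that the equation does not constrain; compare \cite{PR}.

\begin{lemma}\label{lem:tight}
We can write $\sigma_0=\alpha_0\sigma$ as follows. The assignment $\sigma$ takes values in $(\Sigma\setminus\{\#\})^*$, for an alphabet with involution $\Sigma\supseteq A$ with $|\Sigma\setminus A|\le2m$. The morphism $\alpha_0:\Sigma^*\to A^*$ is nonerasing and fixes $A$. Both respect the involution. The word $w=\sigma(\Winit)$ satisfies $w=\ov w$, and:
\begin{itemize}
\item[(T)] every factor of length at least $2$ of some $\sigma(X)$ has an occurrence in $w$ that is not contained in the image of a single symbol of $\Winit$.
\end{itemize}
\end{lemma}
\begin{proof}
Ignore (T) and the bound on $\Sigma$. Choose such a factorization with $|w|$ minimal and with all letters of $\Sigma\setminus A$ in use. Suppose that $f$ violates (T). Then so does $\ov f$, since the $\#$-free factors of $\Winit$ are closed under bars.

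Mark the point after the first letter of each occurrence of $f$ in $w$, and the point before the last letter of each occurrence of $\ov f$. The marks are symmetric under the reflection of $w$. They lie inside images of variables. They are the same in all occurrences of $\sigma(X)$, and mirrored in $\sigma(\ov X)$. Fuse letters across the marks, and replace each maximal fused word $v$ by a new letter with image $\alpha_0(v)$. Here $v\ne\ov v$, because $\alpha_0(v)$ is nonempty and reduced. This shortens $w$, a contradiction.

By (T) for factors of length $2$, each letter of $\Sigma\setminus A$ is the first letter of some $\sigma(X)$. This bounds $\Sigma$.
\end{proof}

Let $W_0$ be $\Winit$ with the variables of empty image erased. From now on $p\ge0$ is a \emph{level}, and $P=p+1$.

\subsubsection{Markers}
If $\per(\sigma(X))>p$, the \emph{marker} $\pi^p_X$ is the shortest prefix of $\sigma(X)$ that is not $p$-periodic. Removing its last letter leaves its \emph{periodic part}, which is $p$-periodic. Each marker has a \emph{base point}. At level $0$ the marker is a letter, and the base point is its left end. The base point of $\pi^P_X$ is the base point of the last occurrence of $\pi^p_X$ in it. A barred marker $\ov\pi$ carries the mirror image of the base point of $\pi$.

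\begin{lemma}\label{lem:marker}
If $\per(\pi^p_X)>P$, then $\pi^P_X=\pi^p_X$, with the same base point. Otherwise $|\pi^p_X|<2P$. The base point of a marker of level $P$ is at distance between $1$ and $3P$ from its right end.
\end{lemma}
\begin{proof}
The first claim is clear, and so is the second for $p=0$. Let $p\ge1$ and $\per(\pi^p_X)=P$, and let the periodic part have period $q\le p$. If that part had length at least $P+q$, Fine and Wilf would make $\pi^p_X$ $p$-periodic. So $|\pi^p_X|\le P+q<2P$.

If $\pi^P_X=\pi^p_X$, then $p\geq1$ and the last claim follows by induction. Otherwise $\pi^p_X$ is a prefix of the periodic part of $\pi^P_X$, and recurs in it with some period $q\le P$. Its last occurrence therefore starts within $q+|\pi^p_X|<3P$ of the end of $\pi_X^P$.
\end{proof}

Let $S_0$ be the set of all points of $w$. For $p\ge1$, let $S_p$ consist of the points next to a $\#$ and the base points of all occurrences in $w$ of markers of level $p$ and their bars. Then $S_P\subseteq S_p$, and each $S_p$ is symmetric under the reflection of $w$.

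A \emph{$p$-segment} is an interval $[x,y]$ between consecutive points of $S_p$. If it carries $\#$, its \emph{name} is $\#$. Otherwise its name is the triple
\[(\,w[x-2p,x],\ w[x,y],\ w[y,y+2p]\,),\]
truncated at the ends of $w$. Names at level $0$ are just letters. The bar of a name is the name of the reflected segment.

\begin{lemma}\label{lem:names}
$P$-segments with the same name are divided into $p$-segments with the same sequence of names.
\end{lemma}
\begin{proof}
Let $p\ge1$, the case $p=0$ being trivial. A point of $S_p$ inside a $P$-segment is not in $S_P$. By Lemma~\ref{lem:marker} it is the base point of a marker, or a barred marker, of length less than $2P$. That occurrence is visible in the name of the $P$-segment. So are the contexts of length $2p$.
\end{proof}

\subsubsection{Cores}
At level $0$ all points of $\sigma(X)$ are called \emph{safe}. For $p\ge1$, a point $o$ of $\sigma(X)$ is \emph{safe} if $\pi^p_X$ exists and
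\[|\pi^p_X|+2p\ \le\ o\ \le\ |\sigma(X)|-|\pi^p_{\ov X}|-2p.\]
A marker or barred marker of level $p$ based at a safe point $o$ lies inside $\sigma(X)$. Indeed, suppose it protruded on the left. Then $\sigma(X)[0,o]$ would lie in its periodic part, although it contains $\pi^p_X$. The right side is symmetric. So the safe points in $S_p$, and the names of the segments between them, are the same in all occurrences of $\sigma(X)$.

Call $X$ \emph{open} at level $p$ if at least two of its safe points are in $S_p$. Its \emph{$p$-core} is then the part between the first and the last of them. A $P$-core lies inside the $p$-core, and the cores of $X$ and $\ov X$ are mirror images.

\subsubsection{The path of a solution}
Obtain $W_p$ from $w$ by replacing the core in each occurrence of an open variable by that variable, and every remaining $p$-segment by its name. For $p=0$ this gives $W_0$. The \emph{value} of a name is the image under $\alpha_0$ of its middle component, and $\mu_p$ is $\mu_0$ of the value. For $p\ge1$ we replace the names other than $\#$ by working letters, in order of first appearance and respecting the involution. For $p\geq|w|$ there are no markers. Then $(W_p,\mu_p)$ is final, and its words $w_i$ have the values $\sigma_0(X_i)$.

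For $X$ open at level $p$, let $\tau(X)$ be its $p$-core written in names of level $p$, with the $P$-core, if there is one, replaced by $X$. Names that do not occur in $B(W_p)$ become fresh letters. They lie inside variables, so their values are reduced. Factorize $\tau(W_p)$ at the points of $S_P$. By Lemma~\ref{lem:names} and symmetry, the equalities required in Definition~\ref{def:move} hold. They give an admissible vector if we abbreviate some factors $u_i^{e_i}$ of $\tau$ by power letters.

Suppose that progress fails. Then all $f_j$ are single symbols, and $x_j\mapsto f_j$ induces a bijection $B(W_P)\to B(W_p)$ that preserves bars and values. By our numbering the two extended equations and their values coincide, and we skip the step. All other steps are moves, which we call the \emph{moves of $\sigma_0$}. If the list contains them, then $\cA$ produces $\sigma_0$: in each move we give the fresh letters their values and use the true exponents.

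\subsection{Listing the moves}\label{sub:list}
It remains to prove the following, for a suitable choice of the abbreviations.

\begin{proposition}\label{prop:list}
We can compute a list of moves of polynomial length, each with $r\in\Oh(m)$, that contains the moves of all solutions. This takes time $n^{\Oh(m^2)}$, or space $(m\log n)^{\Oh(1)}$.
\end{proposition}

We keep the notation above and fix the step from $p$ to $P$.

\subsubsection{Spelling the solution}
\begin{lemma}\label{lem:spell}
There is a family $\cY$ of $\Oh(m)$ $P$-periodic factors of the words $\sigma(X)$ with the following property. Each $\sigma(X)$ is a product of its $P$-core, if there is one, and of $\Oh(n)$ members of $\cY\cup A$. Regarding the members of $\cY$ as formal symbols, this product is specified by $\Oh(\log n)$ bits.
\end{lemma}
\begin{proof}
Put all $P$-periodic images of variables into $\cY$. For any other $X$, the part before the safe zone is a product of at most four $P$-periodic words, and so is the part after it. If there is no safe point, then eight such words cover $\sigma(X)$. Outside the core there remain at most two factors $g$, and they have no point of $S_P$ in their interior.

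If $|g|\le1$, put $g$ into $\cY$. Otherwise (T) gives $g=s\,\sigma(v)\,t$. Here $v$ is a possibly empty factor of $W_0$, the word $s$ is a nonempty suffix of the image of the preceding symbol, and $t$ is a nonempty prefix of the image of the following one.

Suppose that $t$, or the image of a symbol of $v$, were not $P$-periodic. It would begin with a marker of level $P$. This marker lies in $g$ and has its base point in the interior of $g$, which is impossible. Symmetrically, $s$ is $P$-periodic. Add $s$ and $t$ to $\cY$, and specify $v$ by two positions in $W_0$.
\end{proof}

We close $\cY$ under bars, and spell $\sigma(\ov X)$ as the mirror image of $\sigma(X)$. Call a point of an occurrence of $y\in\cY$ \emph{deep} if it is at distance at least $4P$ from both ends.

\begin{lemma}\label{lem:deep}
No deep point of $y$ is in $S_P$. Suppose that some deep point is in $S_p$. Then $\per(y)=P$. The deep points in $S_p$, and the names of the segments between them, repeat with period $P$ and do not depend on the occurrence of $y$. If the occurrence lies in $\sigma(X)$, its deep points are safe at level $p$.
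\end{lemma}
\begin{proof}
Let a marker $\pi$ of level $p'\in\{p,P\}$, with $p'\ge1$, be based at a deep point. The case of a barred marker is symmetric. By Lemma~\ref{lem:marker}, $\pi$ ends inside $y$. Either it lies in $y$, or its periodic part overlaps $y$ in at least $4P$ letters and Fine and Wilf applies. In both cases $p'<\per(\pi)\le\per(y)\le P$. Hence $p'=p$ and $\per(y)=P$. By Lemma~\ref{lem:marker} again, $|\pi|<2P$, so $\pi$ lies in $y$. This proves all claims but the last. For $p=0$ the claims about $S_p$ are trivial.

For the last claim let $p\ge1$. The periodic part of $\pi^p_X$ overlaps $y$ in fewer than $2P$ letters, since otherwise $\per(y)\le p$. So the safe zone begins at most $2P+2p$ letters after the start of $y$. The other end is symmetric.
\end{proof}

Suppose that $|y|\ge12P$ and that $y$ has a deep point in $S_p$. Write
\[y=y'\,u\,z\,y'',\qquad |u|=P,\quad z=u^e,\quad e\ge1,\quad |y'|,|y''|<5P,\]
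where the ends of $u$ and of $z$ are deep points in $S_p$. Decompose $\ov y$ as the mirror image. We call $z$ a \emph{power}. By Lemma~\ref{lem:deep}, each occurrence of $uz$ in our spelling lies in a $p$-core and contains no point of $S_P$. The names in $z$ are those of $u$, repeated $e$ times. These are the $\Oh(m)$ factors of $\tau$ that we abbreviate by power letters. The condition $\mu(u_i)=\mu(u_iu_i)$ holds because $\alpha_0(uz)$ is reduced.

Now $w$ is spelled by a word $\Omega$ of length $\Oh(n^2)$ over $A$ and $\Oh(m)$ further symbols. Each further symbol is a $P$-core, a power, a word shorter than $12P$, or a word with no deep point in $S_p$. Call the ends of the symbols of $\Omega$ \emph{cuts}. Call a point of $S_p$ \emph{visible} if it is not in the interior of a $P$-core or a power. Every visible point is within $12P$ of a cut.

\subsubsection{Locating the visible points}
Let $p\ge1$, and fix a critical point in each marker $\pi$ of level $p$. No $\delta\le p$ is a local period there. Taking for $\delta$ the least period of the periodic part shows that the critical point is within $p$ of the end of $\pi$. So it is within $3P$ of the base point. Barred markers carry the mirrored critical points.

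A \emph{placement} of $\pi$ in a word $y$ is a point $o$ of $y$ such that $\pi$, positioned with its critical point at $o$, agrees with $y$ wherever they overlap.

\begin{lemma}\label{lem:place}
Two placements of a marker, or barred marker, of level $p$ in the same word are more than $p$ apart.
\end{lemma}
\begin{proof}
Let $o<o'$ be placements. As far as $\pi$ extends, $y[o,o']$ agrees with what follows the critical point, by the first placement. It agrees with what precedes the critical point, by the second. So $o'-o$ is a local period.
\end{proof}

A visible point is a cut, or the base point of an occurrence of a marker or barred marker. In the second case the critical point of that occurrence is a cut, or a placement in a symbol of $\Omega$ within $15P$ of one of its ends. As $P\le2p$, there are only $\Oh(1)$ such placements for each marker and each symbol.

We choose as \emph{parameters} the following $\Oh(m^2)$ words and their bars:
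\begin{itemize}
\item the symbols of $\Omega$ outside $A$, and two words of lengths $2p$ and $2P$;
\item the prefixes of each $\sigma(X)$ that end at the two ends of its $p$-core;
\item the two halves of each marker of level $p$ or $P$, cut at the base point;
\item for each marker of level $p\geq1$, the factor between its base point and its critical point;
\item for each symbol of $\Omega$ outside $A$, its prefixes ending at the placements just described.
\end{itemize}
For $p=0$, all symbols other than cores and powers have fewer than $12$ letters. In place of the last item we then take all their prefixes.

The \emph{sketch} of the step records the discrete data:
\begin{itemize}
\item whether $p=0$, and which variables are erased, are open, or have markers at the two levels;
\item the alphabet $\Sigma$, with $\mu_0\alpha_0$ on $\Sigma\setminus A$;
\item the spellings from Lemma~\ref{lem:spell}, and which members of $\cY$ are decomposed;
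\item the role of each parameter, and on which side of each critical point the base point lies.
\end{itemize}
A sketch takes $\Oh(m^2+m\log n)$ bits and determines $\Omega$ as a formal word.

\subsubsection{Tests}
An \emph{expression} is a group word over $\Sigma$ and the parameters. We evaluate it in the free group with basis $\Sigma$, in which $\ov a$ and $a^{-1}$ are unrelated. It is \emph{positive} if its value lies in $\Sigma^*$. The bar extends to expressions as an anti-automorphism. For words $u,v,t$, the \emph{test} $(u,v,t)$ asks whether $u$ and $v$ have a common prefix of length $|t|$. Comparisons of lengths, the prefix relation and equality all reduce to tests.

\begin{lemma}\label{lem:tests}
Let $L$ expressions of length at most $L$ in $M$ parameters be given, where $|\Sigma|,M\le L$. In time $L^{\Oh(M)}$, or in space $(M\log L)^{\Oh(1)}$, we can list tables with the following property. For every choice of words for the parameters, some table correctly answers all tests on triples of positive expressions from the given ones.
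\end{lemma}
\begin{proof}
Put $\beta=2|\Sigma|+2$, and give the letters distinct digits $d(a)\in\{2,4,\dots,\beta-2\}$. Sending $a$ to $x\mapsto(d(a)+x)/\beta$ defines a homomorphism from the free group to the affine group of $\mathbb R$. A word $u$ goes to $x\mapsto r(u)+s(u)x$, where
\[r(u)=\sum_i d(u_i)\beta^{-i}\in[0,1),\qquad s(u)=\beta^{-|u|}.\]
The test $(u,v,t)$ holds if and only if $s(u),s(v)\le s(t)$ and $|r(u)-r(v)|<s(t)$. Indeed, a first mismatch at position $i$ forces $|r(u)-r(v)|>\beta^{-i}$.

For an expression, $r$ and $s$ are Laurent polynomials in the $2M$ numbers $r(y),s(y)$, where $y$ ranges over the parameters. Their denominators are powers of $\beta$ and of the $s(y)$, so they are positive and can be cleared. All tests are thus decided by the signs of $\Oh(L^3)$ integer polynomials of degree $\Oh(L)$ with coefficients of $L^{\Oh(1)}$ bits. Apply Theorem~\ref{thm:signs}.
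\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:list}}
We show how to recover the move from its sketch and the answers to tests. The tests concern polynomially many expressions of polynomial length, which depend only on the sketch. A point $x$ of $w$ is represented by an expression $g$ with value $w[0,x]$. Then $g^{-1}\Omega$ and $\ov g$ are positive, and they give the text on the two sides of $x$.

The sketch provides such expressions for all cuts, for the ends of the $p$-cores, and for the chosen placements in every occurrence of every symbol of $\Omega$. Let $g$ be a cut or such a placement, and let $v$ be the factor between the base point and the critical point of a marker or barred marker. One test tells whether $v$ follows the point $g$, and one whether it precedes it. If it does, then $gv$, respectively $gv^{-1}$, represents a point too. The points so obtained include all visible ones. For $p=0$ the prefix parameters give them directly. In particular, there are only polynomially many visible points.

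If $g$ and $g'$ represent points $x\le x'$, then $g^{-1}g'$ is positive with value $w[x,x']$. Tests therefore determine:
\begin{itemize}
\item the order of our points, and the letters next to them;
\item which of them lie in $S_p$ and in $S_P$, by comparing both sides with the halves of the markers;
\item whether two segments between them have equal or mutually barred names, using the parameters of lengths $2p$ and $2P$ for the contexts.
\end{itemize}
They also determine $\mu_p$ and $\mu_P$. The words $\sigma_0(X)$ are reduced, so the value of a segment can fail to be reduced only at a cut. Thus its image under $\mu_0$ can be read from the letters next to its ends and next to the cuts inside it.

The intervals between consecutive visible points are $p$-segments, $P$-cores and powers. Listing them gives $\tau(W_p)$, with its factorization at $S_P$, and hence $W_P$. All powers and $P$-cores lie in $p$-cores, so we also obtain $W_p$ and $\tau$. Each $u_i$ is read from the explicit copy of $u$ next to its power. This is the whole move. The procedure consists of a constant number of rounds of table look-up, counting and sorting. It runs in polynomial time, and also in polylogarithmic space given access to the table.

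Run it on every sketch and on every table that Lemma~\ref{lem:tests} provides for that sketch. There are $n^{\Oh(m^2)}$ such pairs. Keep each output that satisfies Definition~\ref{def:move}, which is a syntactic check. The resulting list contains the moves of every solution. Any other moves in it are harmless by Proposition~\ref{prop:sound}. \qed

\subsection{Finishing the proof}
Build $\cA$ from the list of Proposition~\ref{prop:list}. By Lemma~\ref{lem:exp} with $r\in\Oh(m)$, it has size $n^{\Oh(m^2)}$ before trimming. By Proposition~\ref{prop:sound} and Subsection~\ref{sub:complete} it produces exactly $\Sol(U,V)$. If it has a cycle, this set is infinite. If it has none, it has finitely many paths and the set is finite. So $\cA$ describes $\Sol(U,V)$.

Trimming, emptiness and the existence of a cycle are reachability questions in a graph of size $n^{\Oh(m^2)}$. They can be answered in time polynomial in that size or, by Savitch's theorem, in space $(m\log n)^{\Oh(1)}$. For the space bound we compose the constantly many stages of the construction, recomputing intermediate results on demand. This proves Theorem~\ref{thm:few}.

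For Corollary~\ref{cor:group}, replace each maximal factor $v$ of constants by a new variable $Y$, and add the monoid equation $Y=v$. Then triangulate as in Subsection~\ref{sub:group}. This gives a monoid system of size $\Oh(n)$ in $\Oh(k)$ variables, whose solutions map onto the original ones with finite fibres. Apply Lemma~\ref{lem:single} and Theorem~\ref{thm:few}.

\section{Example of markers, cores and a move}\label{sec:example}
Consider $abX=Xab$ with $\sigma(X)=(ab)^k$ and $k\ge12$. The markers of level $1$ are $ab$ and $\ov b\,\ov a$, both based at their left ends. So $S_1$ cuts $w$ into copies of $ab$, $\ov b\,\ov a$ and $\#$. The $1$-core of $X$ is $(ab)^{k-4}$, and all its segments have the name $c=(ab,ab,ab)$.

At level $2$ there are no markers. The word $\sigma(X)$ is itself a member of $\cY$, and it decomposes as $(ab)^4\,u\,z\,(ab)^4$ with $u=ab$ and $z=u^{k-9}$. The move from $W_1$ to the final equation $W_2$ has $\tau(X)=c^3z_1c^2$ and $u_1=c$. It does not depend on $k$, and every exponent is admissible. The loop in its stage (b) is the cycle that witnesses infinitely many solutions.

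\end{document}
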